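\documentclass[12pt, reqno]{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newenvironment{prf}{\medskip
\noindent {\em Proof.}}{\hfill $\square$ \\}
\newenvironment{rmk}{\medskip
\noindent {\bf Remark.}}{\hfill \mbox{} \\}

\def\ms{\medskip}
\def\bs{\bigskip}
\def\nind{\noindent}
\def\ra{\rightarrow}
\def\lan{\langle}
\def\ran{\rangle}
\def\grd{\nabla}
\def\del{\partial}
\def\lap{\triangle}
\def\R{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bg}{\overline g}
\newcommand{\bM}{\overline M}
\newcommand{\bD}{\overline D}
\newcommand{\bRic}{\overline{\operatorname{Ric}}}
\newcommand{\blap}{\overline{\triangle}}
\newcommand{\bgrd}{\overline{\nabla}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

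\title{Existence and Uniqueness of Static AdS Vacua\\ with Prescribed Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\pagestyle{plain}
\begin{abstract}
Every static conformal structure on $\R\times S^2$ is shown to be the conformal infinity of a static vacuum spacetime with negative cosmological constant and no horizon. The spacetime is unique whenever the optical metric at infinity has nonnegative Gauss curvature.
\end{abstract}

\nind
{\bf MR(2020) Subject Classification} 53C25, 58J05, 83C20

\bs
When the cosmological constant is negative, the Einstein equation needs a boundary condition at infinity, namely a conformal Lorentzian metric. If that metric is static, the natural candidate for a ground state is a static vacuum spacetime without horizon, and one wants to know that there is exactly one. For the round boundary $\R\times S^2$ this is the theorem of Boucher-Gibbons-Horowitz \cite{BGH}: the only such spacetime is anti-de Sitter. Wang \cite{Wang} proved the same in all dimensions for spin manifolds, and in low dimensions without that assumption (see also Qing \cite{Qing}, Chru\'sciel-Herzlich \cite{CH} and Galloway-Woolgar \cite{GW}). Here we take up the question in $3+1$ dimensions for a boundary of arbitrary shape.

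We normalize the Einstein constant to be $-3$. The metric $-V^2dt^2+g$ on $\R\times M^3$, with $V>0$, is then a vacuum solution if
\begin{equation}\label{sta}
\Ric(g)+3g=V^{-1}D^2V,\qquad \lap V=3V .
\end{equation}
Equivalently, the Riemannian metric $G=V^2d\theta^2+g$ on $X=S^1\times M$ satisfies $\Ric(G)=-3G$. A static metric $-N^2dt^2+h'$ on $\R\times S^2$ is conformal to $-dt^2+h$ with $h=N^{-2}h'$, so the boundary condition amounts to a Riemannian metric $h$ on $S^2$.

\begin{defin}
A filling of a smooth metric $h$ on $S^2$ is a solution $(M,g,V)$ of (\ref{sta}) on the interior of a compact connected manifold $\bM$ with $\del\bM=S^2$ such that
\begin{enumerate}
\item $\rho=V^{-1}$ is a smooth defining function on $\bM$,
\item the Fermat metric $\bg=V^{-2}g$ extends to a smooth metric on $\bM$ which induces $h$ on the boundary.
\end{enumerate}
Fillings related by a diffeomorphism equal to the identity on $S^2$ are identified.
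\end{defin}

For example, the anti-de Sitter spacetime fills the unit sphere. Its Fermat metric is the unit hemisphere, and $\rho$ is the sine of the distance to the equator.

The perturbation theory of Graham-Lee \cite{GL}, Biquard \cite{Biq1} and Lee \cite{Lee} gives fillings of all $h$ near the round metric. Anderson-Chru\'sciel-Delay \cite{ACD}, using Anderson's degree theory \cite{And2}, obtained existence when the boundary has a static representative of nonnegative scalar curvature. If $K$ is the Gauss curvature of $h$, this means that $-\lap_h+K/4\geq 0$. It fails, for instance, for two spheres joined by a small neck. A sign condition on the boundary is likewise assumed in the compactness theorems of \cite{And2} and of Chang-Ge \cite{CG}. The uniqueness proofs quoted above all depend on the boundary being round. Our main result is

\begin{thm}\label{main}
Let $h$ be any smooth metric on $S^2$.
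\begin{enumerate}
\item There is a filling of $h$ for which $\bM$ is a ball.
\item If $K\geq 0$, then $h$ has no other filling, whatever the topology of $\bM$. Moreover the Einstein metric $G$ has nonpositive sectional curvature.
\end{enumerate}
\end{thm}

\begin{rmk}
No symmetry or smallness is assumed. Part 2 covers every smooth closed convex surface in $\R^3$, and it shows that all isometries of such a boundary extend to the spacetime. We do not know whether uniqueness holds for every $h$, and we prove nothing about spacetimes with horizons.
\end{rmk}

Both parts are proved by deformation to the round metric. This is made possible by an a priori estimate with no curvature hypothesis.

\begin{thm}\label{cpt}
Let $h_j\ra h$ smoothly on $S^2$, and let $(\bM_j,\bg_j,\rho_j)$ be a filling of $h_j$. Along a subsequence, and after diffeomorphisms equal to the identity on $S^2$, the pairs $(\bg_j,\rho_j)$ converge smoothly up to the boundary to a filling of $h$.
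\end{thm}

The positive mass theorem plays no role. We use instead three geometric facts. First, the least sectional curvature of $\bg$ is attained on the boundary. This resembles Hamilton's maximum principle for the three-dimensional Ricci flow \cite{Ham}, and we use it much as Deruelle \cite{Der} uses positive curvature to deform Ricci expanders. Second, no path through the interior is a shortcut between boundary points, a form of the time delay theorem of Gao-Wald \cite{GaoW}. Together these exclude blow-up at infinity (compare the Liouville theorem in \cite{Lor}). Third, a two-sphere in $M$ cannot be nearly minimal, and this excludes degeneration in the interior. The last argument is modeled on the use of minimal spheres in extinction estimates for the Ricci flow \cite{CM}. We do not use the extension of boundary isometries invoked in \cite{ACD}, whose higher dimensional version fails \cite{Del}.

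\ms

We begin with some formulas. Put
$$T=\Ric(g)+2g=V^{-1}D^2V-g,\qquad p=\grd\log V,\qquad q=|p|^2,\qquad u=V^2(1-q).$$
The tensor $T$ is trace free and divergence free. In a $g$-orthonormal frame
\begin{gather}
\grd_ip_j=T_{ij}+\delta_{ij}-p_ip_j, \label{dp}\\
B_{ijk}:=\grd_kT_{ij}-\grd_jT_{ik}=2(T_{ik}p_j-T_{ij}p_k)+(Tp)_j\delta_{ik}-(Tp)_k\delta_{ij}, \label{cot}\\
\grd u=-2V^2Tp,\qquad \lap u-\grd_pu=-2V^2|T|^2. \label{boc}
\end{gather}
Here (\ref{cot}) is the Ricci identity for $D^2V$ in dimension three. Both (\ref{cot}) and (\ref{boc}) appear in \cite{Wang}.

Let $e$ be a unit vector for $g$. The plane $e^\perp$ has curvature $-1-T(e,e)$ for $g$, so by the conformal change formula its curvature for $\bg$ is
\begin{equation}\label{sec}
\overline{\sec}(e^\perp)=u-2V^2T(e,e).
\end{equation}
In particular $\bg$ has scalar curvature $6u$, and $u$ is smooth on $\bM$. In the same way
\begin{equation}\label{fer}
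\bRic=2\big(T+(1-q)g\big),\qquad \bD^2\rho=-\frac{\rho}{2}\,\bRic,\qquad |\bgrd\rho|^2_{\bg}=q=1-\rho^2u .
\end{equation}
If $E$ is the trace free part of $\bRic$, then (\ref{boc}) becomes
\begin{equation}\label{lapu}
\blap u=-\frac12|E|^2_{\bg}.
\end{equation}

\begin{lem}\label{basic}
Every filling has the following properties.
\begin{enumerate}
\item The boundary is totally geodesic for $\bg$, and at a boundary point all sectional curvatures of $\bg$ equal $K$.
\item $q\leq 3$.
\item $\operatorname{dist}_{\bg}(\cdot\,,\del\bM)\leq C_0\rho$ for a universal constant $C_0$.
\end{enumerate}
\end{lem}

\begin{prf}
On the boundary (\ref{fer}) gives $\bD^2\rho=0$ and $|\bgrd\rho|=1$. So the boundary is totally geodesic, with unit normal $n=\bgrd\rho$. Let $e$ be a unit tangent vector. Differentiating (\ref{fer}) and commuting derivatives,
$$\bRic(e,e)=-2(\bgrd_n\bD^2\rho)(e,e)=-2(\bgrd_e\bD^2\rho)(n,e)+2\,\overline{\sec}(e,n)=2\,\overline{\sec}(e,n).$$
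By the Gauss equation the left side is $K+\overline{\sec}(e,n)$, so $\overline{\sec}(e,n)=K$. The Codazzi equation gives $\bRic(e,n)=0$, and the first statement follows.

We have $q=1$ on the boundary, and (\ref{boc}) can be written as
$$\lap q+3\grd_pq+6(q-1)=2|T|^2.$$
At an interior maximum with $q>1$, equation (\ref{dp}) gives $Tp=(q-1)p$. As $T$ is trace free, $|T|^2\geq\frac32(q-1)^2$ there. Hence $6(q-1)\geq 3(q-1)^2$ and $q\leq 3$.

On the complete manifold $(\R\times M,G)$ the function $\log V$ has Laplacian $3$. If $d$ is the distance from a point $y$, then $\lap_G\cosh d\leq 4\cosh d$ by Laplacian comparison. So $\log V-3\cosh d/(4\cosh 1)$ is subharmonic on the unit ball about $y$. Since $3(\cosh 1-1)/(4\cosh 1)>1/4$, there is a point $y'$ at distance $1$ with $V(y')\geq e^{1/4}V(y)$. Repeating this and projecting to $M$, we obtain a path to infinity. As $q\leq 3$, its $\bg$-length is at most $e^{\sqrt3}\rho(y)\sum_{i\geq0}e^{-i/4}$.
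\end{prf}

By the first statement, the double of $(\bM,\bg)$ is a closed manifold with a $C^{2,1}$ metric.

\begin{lem}\label{minp}
The sectional curvatures of the Fermat metric of a filling are at least $\min K$.
\end{lem}

\begin{prf}
We first compute $\lap T_{ij}=\grd_kB_{ijk}+\grd_k\grd_jT_{ik}$. Since $\dv T=0$, the Ricci identity gives
$$\grd_k\grd_jT_{ik}=(3T^2-3T-|T|^2g)_{ij}.$$
Write $y=Tp$. By (\ref{dp}) and (\ref{cot}) we have $\dv p=3-q$, $\dv y=|T|^2-T(p,p)$ and
\begin{align*}
\grd_iy_j&=\grd_pT_{ij}+p_lB_{jli}+(T^2+T)_{ij}-p_iy_j\\
&=\grd_pT_{ij}+(T^2+T+2qT)_{ij}-3p_iy_j-y_ip_j+T(p,p)\delta_{ij}.
\end{align*}
We substitute these in
$$\grd_kB_{ijk}=2(T^2+T)_{ij}-2y_ip_j-2\grd_pT_{ij}-2(\dv p)T_{ij}+\grd_iy_j-(\dv y)\delta_{ij}$$
and obtain
\begin{equation}\label{lapT}
\lap T+\grd_pT=6T^2-6T-2|T|^2g+4qT-3(y\otimes p+p\otimes y)+2T(p,p)g .
\end{equation}

Let $\sigma$ be the least sectional curvature of $\bg$, a continuous function on $\bM$. Fix an interior point. Diagonalize $T$ there in a frame $e_1,e_2,e_3$ with eigenvalues $\lambda\geq\lambda_2\geq\lambda_3$. Extend $e_1$ to a local unit vector field $e$ such that, at the point,
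$$\grd_1e=0,\qquad \grd_2e=p_1e_2,\qquad \grd_3e=p_1e_3 .$$
Let $f=T(e,e)$ and $F=u-2V^2f$. By (\ref{sec}), $F$ is smooth, $F\geq\sigma$, and $F=\sigma$ at the point. All that follows is evaluated there.

We have $\grd_if=\grd_iT_{11}$ and $T(e,\lap e)=-\lambda|\grd e|^2=-2\lambda p_1^2$. Using $\dv T=0$ and then (\ref{lapT}),
\begin{align*}
\lap f&=(\lap T)_{11}+4p_1(\grd_2T_{12}+\grd_3T_{13})+2p_1^2(\lambda_2+\lambda_3)-4\lambda p_1^2\\
&=(\lap T)_{11}-4p_1\grd_1f-6\lambda p_1^2\\
&=-\grd_pf-4p_1\grd_1f+6\lambda^2-6\lambda-2|T|^2+4q\lambda-12\lambda p_1^2+2T(p,p).
\end{align*}
By (\ref{boc}), $\grd F=-2V^2z$ with $z=\grd f+y+2\lambda p$. Note that $z_1=\grd_1f+3\lambda p_1$. Therefore
\begin{align*}
V^{-2}(\lap-\grd_p)(V^2f)&=\lap f+3\grd_pf+6\lambda\\
&=6\lambda^2-2|T|^2+2\lan p,z\ran-4p_1z_1 .
\end{align*}
Combining this with (\ref{boc}) we arrive at
\begin{equation}\label{key}
\begin{split}
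\lap F-\lan 3p-4p_1e_1,\grd F\ran&=V^2(2|T|^2-12\lambda^2)\\
&=-4V^2(\lambda-\lambda_2)(\lambda-\lambda_3)\leq 0 .
\end{split}
\end{equation}
Thus $\lap\sigma\leq 3|p||\grd\sigma|$ in the barrier sense. By Calabi's maximum principle \cite{Cal}, $\sigma$ attains its minimum on the boundary, where it equals $K$.
\end{prf}

\begin{lem}\label{dist}
The $\bg$-distance between two boundary points equals their $h$-distance.
\end{lem}

\begin{prf}
Since the boundary is totally geodesic, a minimizing curve in $\bM$ is a geodesic. It either lies in the boundary or meets it at most at its endpoints, transversally.

Let $d_P$ be the distance from $P\in\del\bM$, and let $\gamma:[0,l]\ra\bM$ be a minimizing geodesic from $P$ to an interior point. Along $\gamma$ we have $\rho(0)=0$ and $\bRic(\gamma',\gamma')=-2\rho''/\rho$. We apply the second variation formula to parallel normal fields multiplied by $\rho/\rho(l)$. This gives, at $\gamma(l)$ and in the barrier sense,
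$$\blap d_P\leq\frac{1}{\rho(l)^2}\int_0^l\big(2\rho'^2+2\rho\rho''\big)=2\lan\bgrd\log\rho,\bgrd d_P\ran .$$

Now let $P,Q\in\del\bM$, and suppose a minimizing geodesic between them enters the interior. Then $d_P+d_Q$ has an interior minimum, so it is constant by the maximum principle. Any third boundary point therefore lies on a minimizing geodesic from $P$ to $Q$, and that geodesic is contained in the boundary.
\end{prf}

These two lemmas settle the round case. If $h$ is the unit sphere, the double has curvature at least $1$ and diameter at least $\pi$. By Toponogov's theorem it is the unit three-sphere. So $\bM$ is a hemisphere, and (\ref{fer}) determines $\rho$. The filling is anti-de Sitter.

The next lemma is the place where the topology of the boundary will enter.

\begin{lem}\label{depth}
Let $S$ be an embedded two-sphere of $g$-area $A$ which bounds a compact domain $\Omega$ in a filling. Then every point of $\Omega$ is within $g$-distance $\sqrt{2A/\pi}$ of $S$.
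\end{lem}

\begin{prf}
Let $\Sigma$ be a branched immersed sphere in $(M,g)$ with unit normal $\nu$ and bounded mean curvature $H$. Let $p^\top$ be the tangential part of $p$. By (\ref{dp}),
$$\lap_\Sigma\log V=2-T(\nu,\nu)-|p^\top|^2-Hp_\nu .$$
Together with the Gauss equation and $q\leq3$ this gives
\begin{align*}
K_\Sigma\leq-1-T(\nu,\nu)+\frac{H^2}{4}&=\lap_\Sigma\log V+|p^\top|^2-3+Hp_\nu+\frac{H^2}{4}\\
&\leq\lap_\Sigma\log V-p_\nu^2+Hp_\nu+\frac{H^2}{4}\\
&\leq\lap_\Sigma\log V+\frac{H^2}{2}.
\end{align*}
Branch points only increase the total curvature, so by Gauss-Bonnet
\begin{equation}\label{wil}
\int_\Sigma H^2dA\geq 8\pi .
\end{equation}

Let $D$ be the largest distance from $S$ to a point of $\Omega$. Smoothing a function of this distance, we find a smooth function $\phi$ on $M$ which equals $1$ outside $\Omega$, is negative somewhere, has $0$ as a regular value, and satisfies $|\grd\phi|\leq 2/D$. Let $U$ be the component of $\{\phi>0\}$ containing $S$. The metric $\hat g=\phi^{-2}g$ on $U$ is conformally compact, both at $\phi=0$ and at $\rho=0$. So $U$ is exhausted by compact domains $U_\epsilon\supset S$ with strictly convex boundary. There are boundary components of $U_\epsilon$ on both sides of $S$, and hence $S$ is homotopically nontrivial in $U_\epsilon$.

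By Sacks-Uhlenbeck \cite{SU} and Meeks-Yau \cite{MY}, in a compact manifold with convex boundary and $\pi_2\neq0$ the least area of a homotopically nontrivial map of $S^2$ is attained by a branched minimal immersion. We thus get a $\hat g$-minimal sphere $\Sigma$ of $\hat g$-area at most $A$. Its mean curvature for $g$ satisfies $|H|=2|\del_\nu\phi|/\phi$. By (\ref{wil}),
$$8\pi\leq4\int_\Sigma|\grd\phi|^2\phi^{-2}dA\leq\frac{16A}{D^2},$$
which is the claim.
\end{prf}

\nind
{\em Proof of Theorem \ref{cpt}:}
Choose $\kappa$ with $|K_{h_j}|\leq\kappa$ for all $j$. The curvatures of three mutually orthogonal planes add up to $3u$, so Lemma \ref{minp} gives
\begin{equation}\label{two}
-\kappa\leq\overline{\sec}\leq 3u+2\kappa .
\end{equation}

We also note that a bound $|\overline{\sec}|\leq\Lambda$ produces a collar. Let $s$ be the $\bg$-distance to the boundary. A normal geodesic has no focal point before $s=\pi/(2\sqrt\Lambda)$. Along it $\rho(0)=0$, $\rho'(0)=1$ and $|\rho''|\leq\Lambda\rho$, so it cannot return to the boundary before length $\pi/\sqrt\Lambda$. Hence there is $s_0=s_0(\Lambda)$ such that the normal exponential map identifies $\{s\leq s_0\}$ with $[0,s_0]\times S^2$, and there
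\begin{equation}\label{col}
\frac12(ds^2+h)\leq\bg\leq2(ds^2+h),\qquad \frac s2\leq\rho\leq2s,\qquad |\blap s|\leq 1 .
\end{equation}

\ms
{\em Step 1. The curvature of $\bg_j$ is uniformly bounded.} Otherwise, along a subsequence, $\mu_j^2=\max u_j\ra\infty$. Replace $(\bg_j,\rho_j)$ by $(\mu_j^2\bg_j,\mu_j\rho_j)$, which is a filling of $\mu_j^2h_j$. Now $u_j\leq 1$, with equality at a point $y_j$, and $-o(1)\leq\overline{\sec}\leq3+o(1)$. Since $\rho^2u\leq1$, Lemma \ref{basic} shows that $y_j$ is within distance $C_0$ of a boundary point $P_j$.

By (\ref{col}) the doubles do not collapse at $P_j$. A subsequence converges, in the pointed $C^{1,\alpha}$ sense and weakly in $W^{2,r}_{loc}$ in harmonic coordinates, to a complete three-manifold with nonnegative curvature in the sense of Alexandrov. The pointed boundaries converge to the Euclidean plane. By Lemma \ref{dist} this plane is embedded in the limit with its distances preserved. The splitting theorem now shows that the limit is the product of $\R^2$ and a one-manifold. So it is flat, and $u_j\ra0$ weakly.

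On the other hand $\blap u_j$ is bounded by (\ref{lapu}), and $u_j\ra 0$ uniformly on the boundary. Comparison with $o(1)+C(1-e^{-2s})$ on the collar shows that $y_j$ stays a definite distance from the boundary. The interior gradient estimate then gives $u_j\geq1/2$ on a ball of fixed radius about $y_j$. This is a contradiction.

\ms
{\em Step 2. The diameter of $\bg_j$ is uniformly bounded.} By Step 1, (\ref{col}) holds with a uniform $s_0$. The sphere $S=\{s=s_0\}$ has bounded $g$-area, and on it $V$ lies between two positive constants. By Lemma \ref{depth}, all points of $\Omega=\{s\geq s_0\}$ are at bounded $g$-distance from $S$. Since $|\grd\log V|\leq\sqrt3$, the function $V$ lies between two positive constants on all of $\Omega$. This bounds the $\bg$-diameter. The collar bounds the volume from below, so by Cheeger's lemma the injectivity radius of the double is bounded from below.

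\ms
{\em Step 3. Higher derivatives.} We can now apply the theorem of Anderson-Katsuda-Kurylev-Lassas-Taylor \cite{AKKLT}. Its hypotheses are bounds on the Ricci curvatures of the manifold and of its boundary, on the Lipschitz norm of the mean curvature, on the diameter, and on the interior, boundary and normal injectivity radii. It provides boundary harmonic coordinates of uniform size in which $\bg_j$ is controlled in $C^{1,\alpha}$. In these coordinates the metric solves an elliptic boundary value problem whose data are $\bRic$, $h_j$ and the mean curvature, which is zero. So the metric is two derivatives better than $\bRic$ in H\"older spaces.

For the Ricci tensor we use the Bach equation, as in \cite{And1}. The metric $d\theta^2+\bg$ is conformal to the Einstein metric $G$, so its Bach tensor vanishes. With (\ref{lapu}) and Lemma \ref{basic} this gives
\begin{align*}
\blap u&=-\tfrac12|E|^2, & u|_{\del\bM}&=K,\\
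\blap E&=2\bD^2u+\bRic*\bRic, & E|_{\del\bM}&=0,
\end{align*}
where $*$ is a bilinear contraction. The first line bounds $u$ in $W^{2,r}$ for every $r<\infty$. The second, in divergence form, then bounds $E$ in $W^{1,r}$. Hence $\bRic$ is bounded in $C^\alpha$ and $\bg$ in $C^{2,\alpha}$. Applying the Schauder estimates to $u$, $E$ and $\bg$ in turn, we bound all derivatives. The same holds for $\rho$, which is bounded and solves $\blap\rho=-3u\rho$ with zero boundary value.

A subsequence therefore converges smoothly after diffeomorphisms. By (\ref{col}) and Step 2 the limit of $\rho_j$ is a defining function. The boundary values of the diffeomorphisms subconverge smoothly to an isometry onto $(S^2,h)$. We use it to identify the boundary of the limit with $S^2$, and adjust the diffeomorphisms in a collar so that they are the identity there.
\hfill $\square$ \\

Let $\cM$ be the set of all fillings of all smooth metrics on $S^2$, with the convergence of Theorem \ref{cpt}. That theorem says that the map sending a filling to $h$ is proper. It also gives a weaker test for convergence: it is enough that the boundary metrics converge smoothly and that the Fermat metrics converge through $(1+o(1))$-bi-Lipschitz maps fixing the boundary. Indeed, any smooth subsequential limit then has the same Fermat metric, and $\bg$ determines $\rho$ by integrating (\ref{fer}) along normal geodesics. In particular $\cM$ is metrizable.

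We now describe $\cM$ near a filling $(M,g,V)$ of a metric $h_*$. The group $O(2)$ acts on the circle factor of $X=S^1\times M$, and the invariant metrics on $X$ are exactly those of the form $V'^2d\theta^2+g'$. Let $\gamma_h=d\theta^2+h$ and let $P_h$ be its Schouten tensor. Near infinity $G$ has the normal form (see \cite{Gra})
$$G=x^{-2}(dx^2+\gamma_x),\qquad \gamma_x=\gamma_{h_*}-x^2P_{h_*}+O(x^3).$$
With a cutoff function $\chi(x)$ equal to $1$ near $x=0$, we set for $h$ near $h_*$
$$G_h=G+\chi\,x^{-2}\big(\gamma_h-\gamma_{h_*}-x^2(P_h-P_{h_*})\big).$$
Then $|\Ric(G_h)+3G_h|=O(x^3)$. Here and below norms are taken with respect to $G$.

Fix $\delta=5/2$ and $0<\alpha<1$, and write $C^{l,\alpha}_\delta=x^\delta C^{l,\alpha}(X,G)$. Let $\cX$ and $\cY$ be the spaces of $O(2)$-invariant symmetric $2$-tensors in $C^{2,\alpha}_\delta$ and $C^{0,\alpha}_\delta$. Let $\beta=-\dv+\frac12d\tr$ be the Bianchi operator and $\delta^*$ the symmetrized covariant derivative. Define
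$$\Phi(h,k)=\Ric(G')+3G'+\delta^*_{G'}\beta_{G_h}(G'),\qquad G'=G_h+k .$$
This is a smooth map from a neighborhood of $(h_*,0)$ in $C^6\times\cX$ to $\cY$. Its derivative in $k$ at $(h_*,0)$ is $\frac12L$, where $L=\Delta_L+6$ and $\Delta_L$ is the Lichnerowicz Laplacian of $G$. We quote three known facts.

\begin{itemize}
\item[(a)] (Lee \cite{Lee}, Theorems A and C and Proposition D.) The operator $L:C^{2,\alpha}_\delta\ra C^{0,\alpha}_\delta$ is Fredholm of index zero, and its kernel is the $L^2$ kernel. This kernel is trivial if $G$ has nonpositive sectional curvature.
\item[(b)] (Biquard \cite{Biq1}, Chapter I; see also \cite{GL}.) Near $(h_*,0)$ the equation $\Phi=0$ holds if and only if $\Ric(G')=-3G'$ and $\beta_{G_h}(G')=0$. If $G'-G_h$ is small in $C^{4,\alpha}_\delta$, there is a unique small vector field $\xi\in C^{3,\alpha}_\delta$ with $\beta_{G_h}((\exp\xi)^*G')=0$, and $\xi$ tends to zero with $G'-G_h$.
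\item[(c)] (Chru\'sciel-Delay-Lee-Skinner \cite{CDLS}.) An Einstein four-manifold with a $C^2$ conformal compactification and a smooth boundary metric is smoothly conformally compact in the normal coordinates of that boundary metric. The change of coordinates is $C^1$ up to the boundary.
\end{itemize}

Since $L$ is formally self-adjoint, (a) and averaging over $O(2)$ show that $L:\cX\ra\cY$ has index zero and that its range is the annihilator of the invariant $L^2$ kernel.

Let $Z$ be the set of pairs $(h,k)$ with $h$ smooth and $\Phi(h,k)=0$, with the topology of $C^\infty\times\cX$. By elliptic regularity, convergence in $Z$ implies convergence of $k$ in every $C^{l,\alpha}_\delta$.

\begin{lem}\label{chart}
The map $(h,k)\mapsto G_h+k$ is a homeomorphism from a neighborhood of $(h_*,0)$ in $Z$ onto a neighborhood of $(M,g,V)$ in $\cM$.
\end{lem}

\begin{prf}
By (b), $G'=G_h+k$ is an invariant Einstein metric. Since $\delta>2$, the metric $x^2G'$ is $C^2$ up to the boundary, and (c) applies. The normal coordinates are determined by $G'$ and $\gamma_h$, so they respect the action of $O(2)$. Thus $G'$ comes from a filling of $h$. The map to $\cM$ is continuous by the bi-Lipschitz test.

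Next take fillings of metrics $h_j$ which converge to the given one, with Einstein metrics $G_j$. Their normal coordinates converge smoothly, so after diffeomorphisms they are all in normal form on the same collar. There $G_j$ and $G_{h_j}$ agree up to $O(x^3)$. Hence $G_j-G_{h_j}\ra0$ in every $C^{l,\alpha}_\delta$. The vector fields given by (b) are invariant because they are unique. So the fillings are images of points $(h_j,k_j)\ra(h_*,0)$. This shows that every neighborhood of $(h_*,0)$ is mapped onto a neighborhood.

To see local injectivity, suppose that $(h_j,k_j)$ and $(h_j,k_j')$ tend to $(h_*,0)$ and give the same filling. Their Fermat metrics, which are $C^2$ on $\bM$, are then related by isometries $\psi_j$ fixing the boundary. An isometry of $\bg$ fixing the boundary is the identity, so $\psi_j\ra\operatorname{id}$ uniformly. The two Fermat metrics agree on the boundary, and their Christoffel symbols differ by $o(1)x^{\delta-1}$. Their normal geodesics from any boundary point therefore differ by $o(1)x^{\delta+1}$. As $\psi_j$ maps one to the other, $\psi_j=\exp\xi_j$ with $|\xi_j|_G=o(1)x^\delta$. The second derivatives of an isometry are given by the transformation law of the Christoffel symbols, so interpolation yields $\xi_j\ra0$ in $C^{3,\alpha}_\delta$. By the uniqueness in (b), $\xi_j=0$ and $k_j=k_j'$ for large $j$.

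Finally, Fredholm maps are locally proper. So a sequence in a small closed neighborhood of $(h_*,0)$ in $Z$ subconverges as soon as its boundary metrics converge. With injectivity, this proves that the inverse is continuous.
\end{prf}

\nind
{\em Proof of Theorem \ref{main} when $K\geq0$:}
Consider any filling of a metric with $K\geq0$. By Lemma \ref{minp} we have $\bRic\geq0$, so (\ref{fer}) gives
$$V^{-1}D^2V=T+g\geq qg\geq0 .$$
Let $e_0=V^{-1}\del_\theta$ and let $e_1,e_2,e_3$ diagonalize $T$. The curvature operator of $G$ is diagonal in this frame, and the planes $e_0\wedge e_i$ and $e_j\wedge e_k$, with $i,j,k$ distinct, both have curvature $-1-T_{ii}$. So $G$ has nonpositive curvature, and $L$ is invertible by (a).

By uniformization $h=e^{2w}h_0$, where $h_0$ has curvature $1$. For $0\leq t\leq1$ the metric $h_t=e^{2tw}h_0$ has curvature
$$e^{-2tw}\big(1-t+te^{2w}K\big)\geq0 .$$
Let $\Gamma$ be the set of pairs consisting of $t\in[0,1]$ and a filling of $h_t$. It is compact by Theorem \ref{cpt}. By Lemma \ref{chart} and the implicit function theorem, the projection $\Gamma\ra[0,1]$ is a local homeomorphism. It is therefore a covering. We have seen that the fiber over $t=0$ consists of the anti-de Sitter spacetime alone. Hence every fiber is a single point, and $\bM$ is a ball.
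\hfill $\square$ \\

\begin{center}
\rule{7cm}{0.4pt}
\end{center}
\ms

When $K$ changes sign, we cannot exclude that $L$ has a kernel and that the curve of fillings turns back. We will show that, after a small change of the path of boundary metrics, the curve still reaches its end. The transversality needed for this is the static case of an argument of Anderson \cite{And2}.

\begin{lem}\label{onto}
If $M$ is simply connected, there is a finite dimensional space $W$ of smooth symmetric $2$-tensors on $S^2$ such that $d\Phi_{(h_*,0)}:W\oplus\cX\ra\cY$ is onto.
\end{lem}

\begin{prf}
Let $k$ be an invariant element of the $L^2$ kernel of $L$ which is orthogonal to $\del_h\Phi(\dot h)$ for all smooth $\dot h$. By (a) it suffices to show that $k=0$.

The trace and the divergence of $k$ lie in the $L^2$ kernels of $\grd^*\grd+6$ and $\grd^*\grd+3$, so they vanish. By Mazzeo \cite{Maz}, $k$ has a polyhomogeneous expansion at infinity with smooth coefficients. The smallest indicial root of $L$ above $3/2$ is $3$. It is simple and belongs to the trace free tangential tensors \cite{GL}. Thus
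$$k=x\tau+k',\qquad |k'|+|\grd k'|=O(x^{3+\epsilon}),$$
where $\tau$ is an invariant trace free symmetric tensor on $S^1\times S^2$.

Let $\eta$ be the derivative of $G_h$ in the direction $\dot h$. Then $\del_h\Phi(\dot h)=\frac12L\eta-\delta^*\beta\eta$. On a level set of $x$, with unit normal $n=-x\del_x$, we have
$$|\grd_nk+3k|=o(x^3),\qquad |k(n,\cdot)|=o(x^3),\qquad |\grd_n\eta|=o(1),\qquad|\beta\eta|=O(1).$$
Integrating by parts over $\{x\geq\epsilon\}$ and letting $\epsilon\ra0$ gives
$$0=\int_X\lan k,\del_h\Phi(\dot h)\ran=-\frac32\int_{S^1\times S^2}\lan\tau,\dot h\ran_{\gamma_{h_*}} .$$
So the components of $\tau$ along $S^2$ vanish. The mixed components vanish by invariance under $\theta\mapsto-\theta$, and $\tau_{\theta\theta}=0$ since $\tau$ is trace free. Hence $|k|=O(x^{3+\epsilon})$.

Integrating along the $x$-lines from the boundary, we find a vector field $\xi$ near infinity with $|\xi|=O(x^{3+\epsilon})$ such that $k-\mathcal L_\xi G$ has no $dx$ components. Biquard's unique continuation theorem \cite{Biq2} says that an infinitesimal Einstein deformation in this gauge which is $o(x^3)$ vanishes near infinity. So $k=\mathcal L_\xi G$ on a collar.

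Both $G$ and $k$ are real analytic in the interior. Prolonging the equation $\mathcal L_\xi G=k$ once exhibits its solutions as parallel sections of an analytic connection. As in Nomizu's theorem on Killing fields \cite{Nom}, they continue along every path. The fundamental group of the collar maps onto that of $X$, so $\xi$ extends to all of $X$. Now $0=\beta k=(\grd^*\grd+3)\xi$ and $\xi$ decays. Therefore $\xi=0$ and $k=0$.
\end{prf}

\nind
{\em Proof of Theorem \ref{main} in general:}
Let $\cM_0\subset\cM$ consist of the fillings for which $\bM$ is a ball. It is open and closed. Let $h_0$ be a round metric and now put $h_t=(1-t)h_0+th$. By Theorem \ref{cpt} the fillings in $\cM_0$ of the metrics $h_t$, $0\leq t\leq1$, form a compact set. Surjectivity is an open condition. So by Lemmas \ref{chart} and \ref{onto} we can cover this set by finitely many charts, and choose one finite dimensional space $W$, so that $d\Phi$ maps $W\oplus\cX$ onto $\cY$ at every point of every chart. By Theorem \ref{cpt} again, if $a\in W$ is small, these charts contain all fillings in $\cM_0$ of the metrics $h_t+a$.

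In each chart the set
$$\{(t,a,k)\ |\ \Phi(h_t+a,k)=0\}$$
is a smooth manifold of dimension $1+\dim W$, because $\del_k\Phi$ has index zero. By Sard's theorem there are arbitrarily small $a$ which are regular values of the projection to $W$ in all the charts. Fix one, and let $\Gamma$ be the set of pairs consisting of $t\in[0,1]$ and a filling of $h_t+a$ in $\cM_0$. Then $\Gamma$ is compact, and its part over $0<t<1$ is a one-dimensional manifold without boundary.

For $t$ in some interval $[0,t_0)$ the metric $h_t+a$ has positive curvature. By the case already proved, the part of $\Gamma$ over $[0,t_0)$ projects homeomorphically onto $[0,t_0)$. If the fiber over $t=1$ were empty, $\Gamma$ would be a compact one-manifold with exactly one boundary point, and there is no such manifold. So $h+a$ has a filling in $\cM_0$. Letting $a\ra0$ and applying Theorem \ref{cpt} once more, we obtain a filling of $h$ on the ball.
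\hfill $\square$ \\

\end{document}
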